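\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theo}{Theorem}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{defi}[pro]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\mathbf d}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\title{Charged Hard Discs in the Plane Have No Dielectric Phase for $\beta<4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a neutral gas of positive and negative unit charges in the plane, with logarithmic interaction, a hard core, and general finite-range forces. The basic example is the gas of charged hard discs, which Kosterlitz and Thouless predicted to be a conductor whenever the inverse temperature $\beta$ is less than $4$.

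We prove that for every $\beta<4$, at every fugacity and in every translation-invariant equilibrium state, the variance of smooth large-scale charge statistics is asymptotically at least the perfect screening value of Stillinger and Lovett. This excludes a dielectric phase at any density. No clustering property, charge symmetry or correlation inequality is assumed. For hard discs of fugacity at most $1/100$, and again for all $\beta<4$, we deduce that the Stillinger--Lovett sum rule holds with equality and that the charge fluctuations converge to those of a Gaussian free field.

The proof studies the law of one particle given all the others. A counting argument shows that for $\beta<4$ this law spreads over arbitrarily large scales. Each such scale carries an electric current, and averaging these currents over many scales produces the sharp constant.
\end{abstract}

\noindent{\bf keywords:} two-component plasma, charged hard discs, Kosterlitz--Thouless transition, perfect screening, Stillinger--Lovett sum rule, Gaussian free field.

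\section{Introduction}

This paper concerns the charge fluctuations of the grand canonical law
\begin{equation}\label{law}
d\mathbb P_n=\frac1{Z_n}\sum_{N\ge0}\frac{z^{2N}}{(N!)^2}
\exp\Big(\beta\sum_{i<j}q_iq_j\log|x_i-x_j|-\sum_{i<j}u_{q_iq_j}(x_i-x_j)\Big)\,dx_1\dots dx_{2N}.
\end{equation}
The points $x_i$ lie in $\Lambda_n=[-n,n]^2$. The first $N$ of them have charge $q_i=1$ and the others $q_i=-1$. The parameters $\beta>0$ and $z>0$ are the inverse temperature and the fugacity. The short-range potentials $u_{qq'}:\R^2\to(-\infty,+\infty]$ are measurable and bounded below, and for some $r_0\ge1$,
\begin{equation}\label{hypu}
u_{qq'}(x)=u_{q'q}(-x),\qquad u_{qq'}(x)=+\infty\ \text{ if }|x|<1,\qquad u_{qq'}(x)=0\ \text{ if }|x|\ge r_0 .
\end{equation}
When $r_0=1$ this is the gas of \emph{charged hard discs}, also known as the two-dimensional two-component plasma with hard cores, or restricted primitive model. In general the two species may have different sizes. We call \emph{limit state} any weak limit point, as $n\to\infty$, of the law of the configuration seen from a uniformly random point of $\Lambda_n$.

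The planar Coulomb gas is the system for which Kosterlitz and Thouless \cite{KT} (see also Berezinskii \cite{Be}) described the transition that bears their name. An isolated charge in a box of side $L$ has energy $\frac12\log L$ and entropy $2\log L$. Free charges should therefore be present as soon as $\beta<4$, and make the gas a conductor. For $\beta>4$ and low density the charges should bind into neutral groups and form a dielectric. Simulations of hard discs support this picture \cite{CL}.

The two behaviors are distinguished by the fluctuations of the charge. For $f\in C_c^\infty(\R^2)$, set
\begin{equation}\label{defQ}
Q_L=\sum_i q_i\,f(x_i/L),\qquad \sigma^2=\frac1{2\pi\beta}\int_{\R^2}|\nabla f|^2 .
\end{equation}
Suppose that a weak external charge, with potential proportional to $f(\cdot/L)$, is immersed in the gas. By linear response the gas cancels the proportion $\Var(Q_L)/\sigma^2$ of this charge, as measured against $f(\cdot/L)$. The dielectric constant $\epsilon$ is thus given by
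\begin{equation}\label{eps}
\frac1\epsilon=1-\lim_{L\to\infty}\frac{\Var(Q_L)}{\sigma^2}.
\end{equation}
A \emph{dielectric} is a state with $1/\epsilon>0$. The identity $1/\epsilon=0$ is the perfect screening sum rule of Stillinger and Lovett \cite{SL}. Martin and Gruber \cite{MG} derived it under assumptions on the decay of correlations; see \cite{Ma,BM} for reviews.

Most rigorous work on the transition addresses its low temperature side. Fr\"ohlich and Spencer \cite{FS} constructed the Kosterlitz--Thouless phase of the lattice gas, and Marchetti and Klein \cite{MK} extended it to all $\beta>4$ at small fugacity. Dimock and Hurd \cite{DH} treated the same regime in the continuum with a smooth cutoff, and Falco \cite{Fa} constructed the beginning of the critical line on the lattice.

On the other side, Yang \cite{Ya} proved Debye screening at very high temperature, following the method of Brydges and Federbush \cite{BF}. More is known for models with special structure. For point charges, which are stable only when $\beta<2$, there are an exact computation of the thermodynamics \cite{ST} and a large deviation principle \cite{LSZ}, and the limiting value $\beta=2$ is described by free fermions \cite{BW}. For the lattice gas dual to the Villain model, D'Alimonte and Lammers \cite{DL} obtained Debye screening outside the Kosterlitz--Thouless phase.

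The range $2\le\beta<4$ is delicate, because in the dilute gas almost all charges are already bound in dipoles. Gallavotti and Nicol\`o \cite{GN} conjectured an infinite sequence of intermediate phases there, separated by the values $\beta=4-2/p$, and Fisher, Li and Levin \cite{FLL} argued against it. Boursier and Serfaty \cite{BS1,BS2} have described the dipoles, the multipoles and the free energy of the dilute continuum gas in this range, with smeared charges. To our knowledge, it was not known whether charged hard discs conduct for any $\beta\in[2,4)$ at any fugacity. We prove the following.

\begin{theo}\label{th1}
Let $0<\beta<4$ and $f\in C_c^\infty(\R^2)$.

\smallskip\noindent{\bf A. Absence of a dielectric phase.} For every $z>0$ and all potentials satisfying \eqref{hypu}, every limit state satisfies
\[
\liminf_{L\to\infty}\Var(Q_L)\ge\sigma^2 .
\]

\noindent{\bf B. Perfect screening and Gaussian fluctuations.} For charged hard discs with $z\le 1/100$, in every limit state, $\Var(Q_L)\to\sigma^2$ and $Q_L$ converges in law to a centered Gaussian variable of variance $\sigma^2$.
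\end{theo}

Part A is the Kosterlitz--Thouless bound on the transition temperature, at all densities. It applies equally to fluid and to crystalline states. In view of \cite{MK,DH}, the value $4$ is expected to be the best one that does not depend on $z$. At large fugacity we prove only the inequality, which is the direction that excludes a dielectric.

Since $Q_L$ is linear in $f$, part B says that the rescaled charge converges, in finite-dimensional distributions, to the Laplacian of a Gaussian free field. It also shows that the thresholds $4-2/p$ have no effect on the dielectric constant. The analogous central limit theorem for the one-component plasma \cite{LS,BBNY} is proved by transporting the background charge. That device is not available here, since there is no background.

We now define the states we work with and the quantity on which the proof turns, and then state the two results behind Theorem \ref{th1}.

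\subsection{Equilibrium states}

In infinite volume the Coulomb potential is not given by a convergent sum. As in the work of Sandier and Serfaty \cite{SS} on the one-component plasma, we include the electric field in the state, and obtain stationary limits by averaging over the choice of origin.

Fix a smooth radial probability density $\chi$ supported in $\{0.45<|x|<0.5\}$, and put $\eta=\chi*\chi$ and $k=-\log|\cdot|*\eta$. By Newton's theorem,
\begin{equation}\label{newton}
k(x)=-\log|x|\quad\text{for }|x|\ge1,\qquad k(0)\le-\log 0.45 .
\end{equation}
A configuration $\omega=\omega^+\cup\omega^-$ is a set of points at mutual distances at least $1$, each $y\in\omega^\pm$ carrying the charge $q_y=\pm1$. Let $X$ be the set of pairs $\xi=(\omega,U)$, where $U$ is a smooth function, defined up to an additive constant, such that
\begin{equation}\label{poisson}
-\Delta U=2\pi\sum_{y\in\omega}q_y\,\eta(\cdot-y).
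\end{equation}
With the vague topology for $\omega^\pm$ and the locally uniform topology for $\nabla U$, the space $X$ is Polish, and translations act continuously on it.

We write $\xi+(x^+,x^-)$ for the state obtained by adding a positive charge at $x^+$ and a negative one at $x^-$, the potential becoming $U+k(\cdot-x^+)-k(\cdot-x^-)$. The inverse operation is written $\xi-(x^+,x^-)$. The weight of the added pair is
\begin{multline}\label{lambda}
\lambda(\xi;x^+,x^-)=z^2|x^+-x^-|^{-\beta}\exp\Big(-\beta\big(U(x^+)-U(x^-)\big)-u_{+-}(x^+-x^-)\\
-\sum_{y\in\omega}\big(u_{+q_y}(x^+-y)+u_{-q_y}(x^--y)\big)\Big).
\end{multline}

\begin{defi}
An \emph{equilibrium state} is a translation-invariant probability measure on $X$ such that $\E|\nabla U(0)|<\infty$ and, for every measurable $\Psi\ge0$,
\begin{equation}\label{gnz}
\E\sum_{x^+\in\omega^+,\,x^-\in\omega^-}\Psi\big(\xi-(x^+,x^-),x^+,x^-\big)
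=\E\iint\Psi(\xi,x^+,x^-)\,\lambda(\xi;x^+,x^-)\,dx^+dx^- .
\end{equation}
\end{defi}

This is the Georgii--Nguyen--Zessin equation \cite{NZ}, written for neutral pairs. We check in Section \ref{sec2} that every limit state is the law of $\omega$ under an equilibrium state, and that every equilibrium state is a mixture of ergodic ones.

\subsection{Resampling one particle}

Let $K$ be a square of side $s\ge1$ and let $y\in\omega\cap K$. If all other particles are frozen, the Boltzmann law of the particle $y$ in $K$ is the probability measure
\begin{equation}\label{defp}
p_K(y,dx)\ \propto\ \ind_K(x)\exp\Big(-\beta\big(q_yU(x)-k(x-y)\big)-\sum_{y'\in\omega\setminus\{y\}}u_{q_yq_{y'}}(x-y')\Big)dx .
\end{equation}
A \emph{jump} moves the particle from $y$ to $x$, and adds $q_y(k(\cdot-x)-k(\cdot-y))$ to $U$. We denote the resulting state by $\xi'$, and the rescaled dipole moment of the jump by
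\[
\dd=q_y\,\frac{x-y}{s}.
\]
For a function $\Psi$ of the jump we write
\begin{equation}\label{bracket}
\la\Psi\ra_K=\frac1{s^2}\sum_{y\in\omega\cap K}\int\Psi\;p_K(y,dx).
\end{equation}
This is a function of $\xi$. We have $|\dd|\le\sqrt2$, and $\la1\ra_K$ is bounded by an absolute constant because of the hard core. When $K$ is $K(a,s):=a+[-\frac s2,\frac s2)^2$ we write $\la\cdot\ra_{a,s}$. The \emph{current} and the \emph{conductivity} at scale $s$ are the bounded stationary fields
\begin{equation}\label{defJA}
J_s(a)=\la\dd\ra_{a,s},\qquad A_s(a)=\tfrac12\la\dd\otimes\dd\ra_{a,s},
\end{equation}
and we put $\bar A_s=\E A_s(0)$. If each particle is held near a partner, jumps are short and $\bar A_s\to0$ as $s\to\infty$.

\subsection{Statement of main results}

The first result says that free charges exist for $\beta<4$.

\begin{theo}[Unbinding]\label{th2}
Let $0<\beta<4$ and $z>0$. In every ergodic equilibrium state,
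\begin{equation}\label{free}
\limsup_{s\to\infty}\ \tr\bar A_s>0 .
\end{equation}
\end{theo}

Its proof is a rigorous form of the energy--entropy comparison. There are about $L^4$ ways to delete two opposite charges at distance of order $L$ from each other in a box of that size. For a positive proportion of them, the deletion divides the Gibbs weight by at most $CL^\beta$. If \eqref{free} failed, the positions of the deleted charges could almost be recovered from the remaining configuration, and this would force $4\le\beta$.

The second result says that free charges screen, however few they are.

\begin{theo}[Screening by free charges]\label{th3}
Let $\beta,z>0$, and consider an ergodic equilibrium state satisfying \eqref{free}. Then for every $f\in C_c^\infty(\R^2)$ and every $F\in C^2(\R)$ with $F'$ and $F''$ bounded,
\begin{equation}\label{main}
\liminf_{L\to\infty}\ \E\big[F(Q_L)^2-2\sigma^2F'(Q_L)\big]\ge-\sigma^2 .
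\end{equation}
If $\beta<4$, then \eqref{main} holds in every equilibrium state.
\end{theo}

The choice $F(x)=x$ gives the variance bound. Replacing a compactly supported $F$ by its multiples shows that any limit law of $Q_L$ satisfies $\sigma^2(\E F')^2\le\E F^2$. In other words its Fisher information is at most $\sigma^{-2}$, so the variance bound is not produced by rare events.

To prove \eqref{main} we apply the Cauchy--Schwarz inequality to $F(Q_L)$ and a current, as in the classical Bogoliubov inequality of Mermin \cite{Me} or the Cram\'er--Rao bound. A single scale gives a constant that is not sharp, because the current is the sum of a response to the macroscopic field and a local noise of the same order. We show that the noises at widely separated scales are almost orthogonal, whereas the responses are the same. Averaging over many scales therefore removes the noise.

The following questions are left open:
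\begin{itemize}
\item[-] Does the matching upper bound on the variance hold at every fugacity? By the argument of Section \ref{sec5}, it would imply the central limit theorem.
\item[-] Does \eqref{free} hold at $\beta=4$, and slightly above $4$ for each fixed $z$?
\item[-] Do the correlations of dilute charged hard discs decay exponentially for all $\beta<4$?
\end{itemize}

Section \ref{sec2} collects the properties of equilibrium states. Theorem \ref{th2} is proved in Section \ref{sec3}. Theorem \ref{th3} is proved in Section \ref{sec4}, using a covariance estimate whose proof is postponed to Section \ref{sec6}. Theorem \ref{th1} is deduced in Section \ref{sec5}. Constants $C$ may depend on $\beta$, $z$, $u$ and $\chi$, and constants $C_g$ also on a test field $g$. They never depend on the scales $s,t,\tau,L$.

\section{Equilibrium states and reversibility}\label{sec2}

Under $\mathbb P_n$, attach to $\omega$ the potential $U=\sum_yq_yk(\cdot-y)$. Let $\bar{\mathbb P}_n$ be the law of $(\omega,U)$ seen from an independent uniform point of $\Lambda_n$.

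\begin{pro}\label{exist}
The sequence $(\bar{\mathbb P}_n)$ is tight on $X$, and its limit points are equilibrium states. In particular every limit state is the law of $\omega$ under an equilibrium state.
\end{pro}

\begin{proof}
For a smooth compactly supported $\rho$ with integral zero, let
\[
D(\rho)=-\iint\log|x-x'|\,\rho(x)\rho(x')\,dx\,dx'=\frac1{2\pi}\int|\nabla(\log|\cdot|*\rho)|^2 .
\]
Put $\rho_\omega=\sum_yq_y\chi(\cdot-y)$. By \eqref{newton},
\begin{equation}\label{onsager}
-\sum_{i<j}q_iq_j\log|x_i-x_j|=\tfrac12D(\rho_\omega)-Nk(0).
\end{equation}
The short-range energy is at least $-CN$ and $Z_n\ge1$, so the $\mathbb P_n$-expectation of $e^{\beta D(\rho_\omega)/2}$ is at most $e^{Cn^2}$. By Jensen's inequality, that of $D(\rho_\omega)$ is at most $Cn^2$. Since $\int|\nabla U|^2\le2\pi D(\rho_\omega)$, the $\bar{\mathbb P}_n$-expectation of $\int_{B_R}|\nabla U|^2$ is at most $CR^2$ for every $R$.

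The Laplacian of $\nabla U$ is uniformly bounded by \eqref{poisson}. Interior estimates give $\|\nabla U\|_{C^1(B_R)}\le C_R(1+\|\nabla U\|_{L^2(B_{R+1})})$. As the set of configurations is compact, tightness follows. A limit point is translation-invariant by construction, and satisfies $\E|\nabla U(0)|^2\le C$ by Fatou's lemma.

It is enough to check \eqref{gnz} for bounded continuous $\Psi$ that vanish unless $|x^\pm|\le R$ and $|U(x^+)-U(x^-)|\le R$, for some $R$. Both sides are then expectations of bounded continuous functions of $\xi$. For the right-hand side this uses that the functions $e^{-u_{qq'}}$ are bounded and that translation is continuous in $L^1_{\rm loc}$. By \eqref{law}, the identity holds for $\mathbb P_n$ seen from any point at distance more than $R$ from $\partial\Lambda_n$. It therefore holds for $\bar{\mathbb P}_n$ up to an error $O(1/n)$, and passes to the limit.
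\end{proof}

\begin{lem}\label{ergodic}
Every equilibrium state is a mixture of ergodic equilibrium states. In an ergodic equilibrium state the two species have the same positive density.
\end{lem}

\begin{proof}
Let $\pi(\xi)$ be the weak limit, when it exists, of the law of $\xi$ seen from a uniform point of $\Lambda_n$. By the ergodic theorem $\pi(\xi)$ exists almost surely, is ergodic, and is a version of the conditional law of $\xi$ given $\pi(\xi)$.

Adding a pair modifies $\omega$ in a bounded set, and modifies $\nabla U$ by a field tending to $0$ at infinity. Hence $\pi(\xi+(x^+,x^-))=\pi(\xi)$. We may thus multiply $\Psi$ in \eqref{gnz} by any nonnegative function of $\pi(\xi)$, which shows that \eqref{gnz} holds for this $\Psi$ in almost every ergodic component. Both sides of \eqref{gnz} define finite measures when $x^\pm$ are restricted to a bounded set, so countably many $\Psi$ suffice. The integrability of $\nabla U(0)$ also passes to almost every component.

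The mean of $\nabla U$ is constant in space, so taking expectations in \eqref{poisson} shows that the two densities are equal. If they were zero, $\omega$ would be empty almost surely. For $\Psi=1$ the left-hand side of \eqref{gnz} would then vanish, while the right-hand side would not.
\end{proof}

\begin{lem}[Reversibility]\label{rev}
Consider an ergodic equilibrium state and a square $K$. Almost surely the normalizing constants in \eqref{defp} are positive and finite. For every measurable $\Psi$ that is nonnegative or bounded,
\begin{equation}\label{eqrev}
\E\la\Psi(\xi,\xi',y,x)\ra_K=\E\la\Psi(\xi',\xi,x,y)\ra_K .
\end{equation}
Moreover the measure $p_K(y,\cdot)$ computed in $\xi$ equals the measure $p_K(x,\cdot)$ computed in $\xi'$.
\end{lem}

\begin{proof}
The last assertion is clear from \eqref{defp}, as is the finiteness. We prove the rest for jumps of positive particles; negative ones are treated in the same way.

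Almost surely $\omega^-$ is not empty. The weights $\theta(x^-,\omega^-)=e^{-|x^-|}/\sum_{y'\in\omega^-}e^{-|y'|}$ have sum $1$ over $x^-\in\omega^-$, and are not affected by the jump. In a state $\xi+(y,x^-)$ with $\lambda(\xi;y,x^-)>0$, comparison of \eqref{lambda} with \eqref{defp} shows that $p_K(y,dx)$ is proportional to $\ind_K(x)\lambda(\xi;x,x^-)\,dx$. Insert the weights $\theta$ and apply \eqref{gnz}. The left-hand side of \eqref{eqrev} becomes
\[
\frac1{s^2}\,\E\int dx^-\,\theta(x^-,\omega^-\cup\{x^-\})\iint_{K\times K}
\frac{\lambda(\xi;y,x^-)\,\lambda(\xi;x,x^-)}{\int_K\lambda(\xi;\cdot,x^-)}\,
\Psi\big(\xi+(y,x^-),\xi+(x,x^-),y,x\big)\,dy\,dx .
\]
The set where the denominator vanishes has no mass for $\ind_K(y)\lambda(\xi;y,x^-)\,dy$, which proves the positivity. The kernel is symmetric in $x$ and $y$, which proves \eqref{eqrev}.
\end{proof}

\section{Unbinding of charges: proof of Theorem \ref{th2}}\label{sec3}

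We assume that $\bar A_s\to0$ as $s\to\infty$ and show that $\beta\ge4$.

\subsubsection*{Step 1: Resampling produces little entropy}

Cut a square $K$ of side $s$ into four equal squares $K_1,\dots,K_4$, and let $K[y]$ be the one containing $y$. Define
\[
h(s)=\E\Big\la\log\frac1{p_K(y,K[y])}\Big\ra_K ,
\]
which does not depend on the position of $K$. Write $\pi_i=p_K(y,K_i)$. By Lemma \ref{rev} we may replace $K[y]$ by $K[x]$ in this definition, so
\[
h(s)=\E\Big\la\sum_{i=1}^4\pi_i\log\frac1{\pi_i}\Big\ra_K
\le C\,\E\big\la(1-\max_i\pi_i)^{1/2}\big\ra_K
\le C\Big(\E\la\ind_{x\notin K[y]}\ra_K\Big)^{1/2}.
\]
Let $\delta\in(0,1)$. If $x\notin K[y]$, then either $y$ is within distance $\delta s$ of $\partial K[y]$, or $|\dd|\ge\delta$. The density of particles is constant and bounded, so
\[
\E\la\ind_{x\notin K[y]}\ra_K\le C\delta+2\delta^{-2}\tr\bar A_s .
\]
It follows that $h(s)\to0$ as $s\to\infty$.

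\subsubsection*{Step 2: Most particles are bound}

Fix $\ep>0$. Let $L=2^m\ge r_0$, and consider the squares $S=[0,L)^2$ and $S'=S+(2L,0)$. For $y\in\omega\cap S$ and $0\le j\le m$, let $S_j(y)$ be the dyadic square of side $2^j$ containing $y$. We say that $y$ is \emph{bound} if
\[
p_S(y,S_0(y))\ge L^{-\ep}.
\]
Bound particles of $S'$ are defined in the same way. The measure $p_{S_j(y)}(y,\cdot)$ is $p_S(y,\cdot)$ conditioned on $S_j(y)$. Therefore
\[
\E\sum_{y\in\omega\cap S}\log\frac1{p_S(y,S_0(y))}
=\sum_{j=1}^m\E\sum_{y\in\omega\cap S}\log\frac1{p_{S_j(y)}(y,S_{j-1}(y))}
=L^2\sum_{j=1}^mh(2^j).
\]
By Step 1 this is $o(L^2\log L)$. By Markov's inequality, the expected number of particles in $S\cup S'$ that are not bound is $o(L^2)$.

\subsubsection*{Step 3: There are many deletable pairs}

Both species are present almost surely. We can thus choose a power of two $M$, and then $M'>0$, such that with probability at least $9/10$ the square $[0,M)^2$ contains particles of both signs and the oscillation of $U$ on it is at most $M'$.

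Call a pair $(x^+,x^-)\in\omega^+\times\omega^-$ \emph{deletable} if one of its points is in $S$, the other is in $S'$, both are bound, and
\[
U(x^+)-U(x^-)\ge-M'.
\]
Let $\mathcal N$ be the number of deletable pairs.

Tile $S$ and $S'$ by squares of side $M$. Call a tile suitable if it contains both signs, the oscillation of $U$ on it is at most $M'$, and all its particles are bound. By Step 2, for large $L$ the expected proportion of unsuitable tiles is at most $1/8$, in $S$ and in $S'$. So with probability at least $1/2$, each of $S$ and $S'$ contains at least $L^2/(2M^2)$ suitable tiles.

Take a suitable tile of $S$, containing particles $x^+$ and $x^-$, and a suitable tile of $S'$, containing particles $y^+$ and $y^-$. Then
\[
\big(U(x^+)-U(y^-)\big)+\big(U(y^+)-U(x^-)\big)\ge-2M',
\]
so one of the pairs $(x^+,y^-)$ and $(y^+,x^-)$ is deletable. Hence, for large $L$,
\begin{equation}\label{lower}
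\E\,\mathcal N\ge\frac{L^4}{8M^4}.
\end{equation}

\subsubsection*{Step 4: There are few deletable pairs}

We count the pairs with $x^+\in S$ and $x^-\in S'$; the others are treated identically. By \eqref{gnz}, their expected number is
\begin{equation}\label{count}
\E\int_S\int_{S'}\ind\big\{(x^+,x^-)\text{ is deletable in }\xi+(x^+,x^-)\big\}\,\lambda(\xi;x^+,x^-)\,dx^-dx^+ .
\end{equation}
All distances between $S$ and $S'$ lie in $[L,4L]$. The potential $\tilde U$ of $\xi+(x^+,x^-)$ satisfies
\[
\tilde U(x^+)-\tilde U(x^-)=U(x^+)-U(x^-)+2k(0)+2\log|x^+-x^-| .
\]
For a deletable pair the left-hand side is at least $-M'$, and \eqref{lambda} gives
\begin{equation}\label{lambdabound}
\lambda(\xi;x^+,x^-)\le Ce^{\beta M'}L^\beta .
\end{equation}

It remains to bound the measure of the domain of integration. In the state $\xi+(x^+,x^-)$, the law $p_S(x^+,dx)$ is proportional to $|x-x^-|^{-\beta}w_\xi(x)\,dx$ on $S$, where
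\[
w_\xi(x)=\exp\Big(-\beta U(x)-\sum_{y\in\omega}u_{+q_y}(x-y)\Big)
\]
depends on $\xi$ only. The factor $|x-x^-|^{-\beta}$ varies on $S$ by a ratio of at most $4^\beta$. So if $x^+$ is bound, it lies in a dyadic unit square that carries a proportion at least $4^{-\beta}L^{-\ep}$ of $\int_Sw_\xi$. Given $\xi$, there are at most $4^\beta L^\ep$ such squares.

The same argument confines $x^-$ to a set of area at most $4^\beta L^\ep$ that depends only on $\xi$. With \eqref{count} and \eqref{lambdabound} we get
\[
\E\,\mathcal N\le Ce^{\beta M'}L^{\beta+2\ep}.
\]
Comparing with \eqref{lower} as $L\to\infty$ gives $\beta+2\ep\ge4$. Since $\ep$ is arbitrary, Theorem \ref{th2} is proved. \qed

\section{Currents and the lower bound: proof of Theorem \ref{th3}}\label{sec4}

We work in an ergodic equilibrium state. Let $(\cdot,\cdot)$ and $\|\cdot\|$ be the scalar product and the norm of $L^2(\R^2,\R^2)$. Let $\Pi$ be the orthogonal projection onto gradients, that is, the Fourier multiplier $\kappa\otimes\kappa/|\kappa|^2$.

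Fix $g\in C_c^\infty(\R^2,\R^2)$ and put $g_L(a)=L^{-1}g(a/L)$. Then
\begin{equation}\label{gL}
\|g_L\|=\|g\|,\qquad \|g_L\|_{L^\infty}\le C_g/L,\qquad\|g_L\|_{L^1}\le C_gL .
\end{equation}
For $s\ge r_0$ we define the bounded random variable
\[
O_s=-\frac1s\int g_L(a)\cdot J_s(a)\,da ,
\]
whose dependence on $L$ and $g$ is left implicit. Reversing a jump changes $\dd$ into $-\dd$. By \eqref{eqrev}, for every bounded measurable $\Phi$ on $X$, we have $\E\la\dd\,\Phi(\xi)\ra_{a,s}=-\E\la\dd\,\Phi(\xi')\ra_{a,s}$. This gives the integration by parts formula
\begin{equation}\label{ibp}
\E[O_s\Phi]=\frac1{2s}\int\E\Big\la\big(g_L(a)\cdot\dd\big)\big(\Phi(\xi')-\Phi(\xi)\big)\Big\ra_{a,s}\,da .
\end{equation}

\begin{lem}\label{first}
Let $f$ and $F$ be as in Theorem \ref{th3}. For fixed $s$, as $L\to\infty$,
\[
\E[O_sF(Q_L)]=(\Pi\bar A_sg,\nabla f)\ \E F'(Q_L)+o(1).
\]
\end{lem}

\begin{proof}
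A jump in $K(a,s)$ changes $Q_L$ by $\frac sL\,\dd\cdot\nabla f(a/L)+O(s^2/L^2)$. It therefore changes $F(Q_L)$ by $\frac sLF'(Q_L)\,\dd\cdot\nabla f(a/L)+O(s^2/L^2)$. By \eqref{ibp} and \eqref{gL},
\[
\E[O_sF(Q_L)]=\E\Big[F'(Q_L)\,\frac1{L^2}\int g(a/L)\cdot A_s(a)\nabla f(a/L)\,da\Big]+O(s/L).
\]
By the mean ergodic theorem, the normalized integral converges in $L^2$ to $(g,\bar A_s\nabla f)$. This equals $(\Pi\bar A_sg,\nabla f)$ because $\bar A_s$ is symmetric.
\end{proof}

The next proposition expresses the almost orthogonality of the noises at different scales. It is proved in Section \ref{sec6}.

\begin{pro}\label{second}
For $r_0\le s\le t$, let
\[
e(s,t)=\limsup_{L\to\infty}\Big|\E[O_sO_t]-2\pi\beta\,(\Pi\bar A_sg,\Pi\bar A_tg)\Big| .
\]
Then $e(s,t)\le C_g$, and $e(s,t)\to0$ as $t\to\infty$ for each fixed $s$.
\end{pro}

\begin{proof}[Proof of Theorem \ref{th3}]
By \eqref{free}, the bounded symmetric matrices $\bar A_s$ have a limit point $A\neq0$ as $s\to\infty$. Given an integer $m$, use Proposition \ref{second} to choose successively $s_1<\dots<s_m$ such that
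\[
|\bar A_{s_i}-A|\le\frac1m\quad\text{for all }i,\qquad e(s_i,s_j)\le\frac1m\quad\text{for }i<j .
\]
Let $O=\frac1m\sum_iO_{s_i}$. The errors $e(s_i,s_i)$ occur in only $m$ of the $m^2$ terms of $\E O^2$, so
\[
\limsup_{L\to\infty}\E\,O^2\le2\pi\beta\|\Pi Ag\|^2+C_g/m .
\]
Expand the inequality $\E\big(F(Q_L)-\frac1{2\pi\beta}O\big)^2\ge0$ and apply Lemma \ref{first}. Letting $L\to\infty$ and then $m\to\infty$, we obtain
\begin{equation}\label{almost}
\liminf_{L\to\infty}\ \E\Big[F(Q_L)^2-\frac{(\Pi Ag,\nabla f)}{\pi\beta}\,F'(Q_L)\Big]\ge-\frac{\|\Pi Ag\|^2}{2\pi\beta}.
\end{equation}

As $g$ varies, the fields $\Pi Ag$ are dense in the range of $\Pi$, even if $A$ is not invertible. Indeed, a field $v$ in this range that is orthogonal to all of them satisfies $Av=0$. Since $\hat v(\kappa)$ is parallel to $\kappa$, it vanishes outside the null set $\{A\kappa=0\}$, so $v=0$. We may therefore let $\Pi Ag$ tend to $\nabla f$ in \eqref{almost}. As $F'$ is bounded, this gives \eqref{main}.

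Now let $\beta<4$. By Theorem \ref{th2}, \eqref{main} holds in every ergodic equilibrium state. The integrand in \eqref{main} is bounded below, so Lemma \ref{ergodic} and Fatou's lemma extend it to all equilibrium states.
\end{proof}

\section{An upper bound and conclusion: proof of Theorem \ref{th1}}\label{sec5}

By Lemma \ref{ergodic} we have $\E Q_L=0$ in every equilibrium state. Part A thus follows from Proposition \ref{exist} and from \eqref{main} with $F(x)=x$.

In the rest of this section we consider hard discs with $\beta<4$ and $z\le1/100$. The upper bound on the variance comes from two classical facts. One is the Gaussian bound that holds when the sine-Gordon measure is positive, see \cite{FP,BM}. The other is that the hard disc partition function does not vanish at small activity, see \cite{Gr,HT}. We include the short proofs.

\begin{lem}\label{positive}
Let $v:\Lambda_n\to[-\frac1{10},\frac1{10}]$ be measurable. Then
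\[
\Xi(v):=\sum_{N\ge0}\frac1{N!}\int_{\Lambda_n^N}\prod_iv(x_i)\prod_{i<j}\ind_{|x_i-x_j|\ge1}\,dx_1\dots dx_N>0 .
\]
\end{lem}

\begin{proof}
For $t\in[0,1]$ and measurable $G\subset\Lambda_n$, write $\Xi_G=\Xi(tv\ind_G)$. Let $T$ be the set of $t$ such that $\Xi_G>0$ and $\Xi_{G\setminus B(x,1)}\le3\,\Xi_G$ for all $G$ and $x$. It contains $0$.

Let $t\in T$ and $G'\subset G$. Denote by $G_r$ the union of $G'$ and of the points of $G$ with first coordinate less than $r$. Singling out the rightmost particle in $G_r\setminus G'$, we find
\[
\Xi_{G_r}=\Xi_{G'}+\int_{G_r\setminus G'}tv(x)\,\Xi_{G_{x\cdot e_1}\setminus B(x,1)}\,dx .
\]
Differentiating $\log\Xi_{G_r}$ in $r$ gives $|\log\Xi_G-\log\Xi_{G'}|\le\frac3{10}|G\setminus G'|$. In particular $\Xi_G\ge e^{-|\Lambda_n|}$ and $\Xi_{G\setminus B(x,1)}\le e^{3\pi/10}\,\Xi_G$, where $e^{3\pi/10}<3$. The functions $t\mapsto\Xi_G$ are Lipschitz uniformly in $G$. Hence $T$ is open and closed in $[0,1]$, and $1\in T$.
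\end{proof}

\begin{lem}\label{upper}
In every limit state, $\limsup_{L\to\infty}\E\,Q_L^2\le\sigma^2$.
\end{lem}

\begin{proof}
Let $\psi\in C_c^\infty(\R^2)$ and $\rho_0=-\Delta\psi/(2\pi\beta)$. In the notation of Proposition \ref{exist},
\begin{equation}\label{square}
-\frac\beta2D(\rho_\omega)+\int\psi\rho_\omega=-\frac\beta2D(\rho_\omega-\rho_0)+\frac{\|\nabla\psi\|^2}{4\pi\beta}.
\end{equation}
Let $\phi$ be the centered Gaussian process, indexed linearly by the neutral test functions, with $\Var\phi(\rho)=\beta D(\rho)$. Let $\vartheta$ be an independent uniform angle, and denote by $\mathbb E_{\phi,\vartheta}$ the expectation over both. Put
\[
v(x)=2ze^{\beta k(0)/2}\cos\big(\vartheta+\phi(\chi(\cdot-x)-\chi)\big).
\]
By \eqref{newton} we have $e^{\beta k(0)/2}\le0.45^{-2}<5$, so $|v|\le1/10$.

Expand the cosines in $\Xi(v)$. The integration over $\vartheta$ selects the neutral configurations. With \eqref{onsager} and \eqref{square}, we obtain
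\[
\int e^{\int\psi\rho_\omega}\,d\mathbb P_n
=e^{\|\nabla\psi\|^2/4\pi\beta}\ \frac{\mathbb E_{\phi,\vartheta}\big[e^{-i\phi(\rho_0)}\,\Xi(v)\big]}{\mathbb E_{\phi,\vartheta}\big[\Xi(v)\big]}
\le e^{\|\nabla\psi\|^2/4\pi\beta},
\]
where the inequality follows from Lemma \ref{positive}. This bound passes to $\bar{\mathbb P}_n$ and to limit states. Applying it to $\pm t\psi$ and letting $t\to0$ yields
\[
\E\Big(\sum_{y\in\omega}q_y\,(\chi*\psi)(y)\Big)^2\le\frac{\|\nabla\psi\|^2}{2\pi\beta}.
\]
Take $\psi=2f_L-\chi*f_L$, where $f_L=f(\cdot/L)$. Then $\|\nabla\psi\|\to\|\nabla f\|$. Since $\chi$ is even, $f_L-\chi*\psi=(\delta_0-\chi)*(\delta_0-\chi)*f_L$ is $O(L^{-4})$, and its support contains $O(L^2)$ particles. The sum above thus differs from $Q_L$ by $O(L^{-2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}, part B]
Part A and Lemma \ref{upper} give $\E Q_L^2\to\sigma^2$. Let $G\in C^2(\R)$ be bounded together with $G'$ and $G''$, and apply \eqref{main} to $F(x)=x+tG(x)$. We get, for every real $t$,
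\[
\liminf_{L\to\infty}\ 2t\,\E\big[Q_LG(Q_L)-\sigma^2G'(Q_L)\big]\ge-t^2\|G\|_{L^\infty}^2 .
\]
Dividing by $|t|$ and letting $t\to0$ from both sides, we find Stein's relation \cite{St}
\[
\E\big[Q_LG(Q_L)-\sigma^2G'(Q_L)\big]\to0 .
\]
The variables $Q_L$ are bounded in $L^2$, hence tight and uniformly integrable. Taking sines and cosines for $G$, we see that the characteristic function $\varphi$ of any limit law solves $\varphi'(r)=-\sigma^2r\varphi(r)$. The limit is therefore Gaussian with mean $0$ and variance $\sigma^2$.
\end{proof}

\section{Proof of Proposition \ref{second}}\label{sec6}

We apply \eqref{ibp} with $\Phi=O_t$. This requires knowing how the current at scale $t$ responds to a jump at scale $s$. The response is linear in the dipole potential of the jump, except close to the jump. There we have no control on the resampling laws, and we use only that they are probability measures, together with reversibility.

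\subsection{Response of the current to a jump}

Fix $r_0\le s\le t$ and $b\in\R^2$, and let $K'=K(b,t)$. For $y'\in\omega\cap K'$, let $\bar x_{y'}$ be the barycenter of $p_{K'}(y',\cdot)$. Then
\[
J_t(b)=\frac1{t^3}\sum_{y'\in\omega\cap K'}q_{y'}(\bar x_{y'}-y').
\]
We introduce the vector-valued measure
\[
m_b(dx')=\frac1{t^3}\sum_{y'\in\omega\cap K'}(x'-\bar x_{y'})\,p_{K'}(y',dx').
\]
It has total mass zero and bounded total variation, so for every continuous function $W$,
\begin{equation}\label{osc}
\Big|\int W\,dm_b\Big|\le C\osc_{K'}W .
\end{equation}

We also need its mean action on linear functions. For a jump from $y'$ to $x'$ in $K'$, write $x'-y'=(x'-\bar x_{y'})-(y'-\bar x_{y'})$. In the tensor square the cross terms integrate to zero in $x'$. The two other terms have the same mean by Lemma \ref{rev}, since the barycenter is unchanged by the jump. Hence $\bar A_t=t^{-2}\,\E\la(x'-\bar x_{y'})^{\otimes2}\ra_{K'}$, which means that
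\begin{equation}\label{einstein}
\frac1t\,\E\int(v\cdot x')\,m_b(dx')=\bar A_tv\qquad\text{for all }v\in\R^2 .
\end{equation}

For $\tau\ge1$ let $\chi_\tau=\tau^{-2}\chi(\cdot/\tau)$, $\eta_\tau=\chi_\tau*\chi_\tau$ and $k_\tau=-\log|\cdot|*\eta_\tau$. To a jump from $\xi$ to $\xi'$ in $K(a,s)$ we associate the smoothed dipole potential
\[
\tilde V(x')=-s\,\dd\cdot\nabla k_s(x'-a),
\]
and the remainder
\[
\mathcal R_{a,b}=J_t(b)(\xi')-J_t(b)(\xi)+\beta\int\tilde V\,dm_b ,
\]
where $m_b$ is computed in $\xi$.

\begin{lem}\label{response}
We have $\displaystyle\int_{\R^2}\E\big\la|\mathcal R_{a,b}|\big\ra_{a,s}\,da\le Cs^2\log\frac{2t}s$.
\end{lem}

\begin{proof}
We use the following elementary fact. Let $p$ be a probability measure on $K'$ with barycenter $\bar x$, let $|\psi|\le C$, and let $\bar x_\psi$ be the barycenter of the probability measure proportional to $e^{-\psi}p$. Then
\begin{equation}\label{tilt}
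\Big|\bar x_\psi-\bar x+\int(x'-\bar x)\psi\,dp\Big|\le Ct\int\psi^2\,dp .
\end{equation}
To see this, expand the exponentials in $\bar x_\psi-\bar x=\int(x'-\bar x)e^{-\psi}dp\big/\int e^{-\psi}dp$.

The jump from $y$ to $x$ adds $V=q_y(k(\cdot-x)-k(\cdot-y))$ to $U$. Let $B=B(a,2s)$ and $r=|x'-a|$. Points outside $B$ are at distance at least $r_0$ from $x$ and from $y$. We have $|\tilde V|\le Cs/(s+r)$ everywhere, and Taylor's formula gives, outside $B$,
\begin{equation}\label{taylor}
|V|+r|\nabla V|\le C\frac sr,\qquad |V-\tilde V|+r|\nabla(V-\tilde V)|\le C\frac{s^2}{r^2}.
\end{equation}
Let $y'\ne y$ be a particle in $K'$, and let $p$ and $p'$ be its laws \eqref{defp} in $K'$ before and after the jump. By Lemma \ref{rev} both are well defined almost everywhere. Outside $B$ the short-range terms are unchanged, so
\begin{equation}\label{prop}
\text{$p'$ is proportional to $e^{-\beta q_{y'}V}p$ on $K'\setminus B$.}
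\end{equation}

\smallskip\noindent{\it Case 1: $|a-b|\ge4t$.} The square $K'$ does not meet $B$, so it contains neither $x$ nor $y$. By \eqref{taylor},
\[
\osc_{K'}V\le\frac{Cst}{|a-b|^2},\qquad\osc_{K'}(V-\tilde V)\le\frac{Cs^2t}{|a-b|^3}.
\]
Apply \eqref{tilt} with $\psi=\beta q_{y'}(V-V(b))$, multiply by $q_{y'}t^{-3}$, and sum over $y'$. Then replace $V$ by $\tilde V$ using \eqref{osc}. This gives
\[
|\mathcal R_{a,b}|\le\frac{Cs^2t^2}{|a-b|^4}+\frac{Cs^2t}{|a-b|^3}.
\]
The integral of the right-hand side over $\{|a-b|\ge4t\}$ is at most $Cs^2$.

\smallskip\noindent{\it Case 2: $|a-b|<4t$.} Put $\gamma_a(x')=s^2/(s+|x'-a|)^2$, so that $\ind_B\le9\gamma_a$. Let $\psi=\beta q_{y'}V\ind_{B^c}$, which is bounded, and let $\tilde p$ be the probability measure proportional to $e^{-\psi}p$. By \eqref{prop}, the total variation of $p'-\tilde p$ is at most $2p'(B)+2\tilde p(B)$, and $\tilde p(B)\le Cp(B)$. By \eqref{taylor},
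\[
\psi^2+|\psi-\beta q_{y'}\tilde V|\le C\gamma_a .
\]
Let $\bar x$ and $\bar x'$ be the barycenters of $p$ and $p'$. These bounds and \eqref{tilt} give
\[
\Big|\bar x'-\bar x+\beta q_{y'}\int(x'-\bar x)\tilde V\,dp\Big|\le Ct\Big(\int\gamma_a\,dp+\int\gamma_a\,dp'\Big).
\]
The jumping particle itself contributes at most $Ct^{-2}$ to each of the three terms of $\mathcal R_{a,b}$. Summing over $y'$, we obtain
\[
|\mathcal R_{a,b}|\le C\big(t^{-2}+\Theta_a(\xi)+\Theta_a(\xi')\big),\qquad
\Theta_a:=\frac1{t^2}\sum_{y'\in\omega\cap K'}\int\gamma_a(x')\,p_{K'}(y',dx').
\]
By \eqref{eqrev}, $\E\la\Theta_a(\xi')\ra_{a,s}=\E\la\Theta_a(\xi)\ra_{a,s}\le C\,\E\,\Theta_a$. Finally, for each $x'\in K'$,
\[
\int_{|a-b|<4t}\gamma_a(x')\,da\le Cs^2\log\frac{2t}s ,
\]
so the same bound holds for the integral of $t^{-2}+\Theta_a$ over $\{|a-b|<4t\}$.
\end{proof}

\subsection{Computing the covariance}

{\it Step 1: Reduction to a linear term.} Take $\Phi=O_t$ in \eqref{ibp}, and use
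\[
O_t(\xi')-O_t(\xi)=\frac1t\int g_L(b)\cdot\Big(\beta\int\tilde V\,dm_b-\mathcal R_{a,b}\Big)db .
\]
By Lemma \ref{response} and \eqref{gL}, the remainder contributes at most
\[
\frac C{st}\,\|g_L\|_{L^\infty}\|g_L\|_{L^1}\,s^2\log\frac{2t}s\le C_g\,\frac st\log\frac{2t}s .
\]
For the linear term, the definition of $A_s$ gives
\[
\frac1{2s}\big\la(g_L(a)\cdot\dd)\,\tilde V(x')\big\ra_{a,s}=-\nabla k_s(x'-a)\cdot A_s(a)g_L(a).
\]
For a bounded compactly supported vector field $Y$, set $W_\tau[Y]=-\dive(k_\tau*Y)$. Then
\begin{equation}\label{gradW}
\nabla W_\tau[Y]=2\pi\,\eta_\tau*\Pi Y ,
\end{equation}
and we have shown that
\begin{equation}\label{reduction}
\Big|\E[O_sO_t]-\beta\,\mathcal T\big(W_s[A_sg_L]\big)\Big|\le C_g\,\frac st\log\frac{2t}s,\qquad
\mathcal T(W):=\frac1t\,\E\int g_L(b)\cdot\Big(\int W\,dm_b\Big)db .
\end{equation}
We split $A_sg_L=\bar A_sg_L+Y$, where $Y=(A_s-\bar A_s)g_L$.

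\medskip\noindent{\it Step 2: The mean part.} The field $v=\Pi\bar A_sg$ has a rapidly decreasing Fourier transform, so it is bounded and Lipschitz. By \eqref{gradW}, the deterministic function $W_s[\bar A_sg_L]$ has gradient $2\pi L^{-1}v(b/L)+O(t/L^2)$ on $K(b,t)$. Using \eqref{osc}, \eqref{einstein} and \eqref{gL}, we find
\begin{equation}\label{mean}
\lim_{L\to\infty}\mathcal T\big(W_s[\bar A_sg_L]\big)=2\pi\,(g,\bar A_tv)=2\pi\,(\Pi\bar A_sg,\Pi\bar A_tg).
\end{equation}

\medskip\noindent{\it Step 3: The fluctuating part.} Let $\tau\in[s,t]$. The field $\nabla(k_s-k_\tau)$ vanishes outside $B(0,\tau)$ and is bounded by $C/|x|$. So $|W_s[Y]-W_\tau[Y]|\le C_g\tau/L$, and
\begin{equation}\label{short}
\big|\mathcal T\big(W_s[Y]-W_\tau[Y]\big)\big|\le C_g\,\frac\tau t .
\end{equation}
Next, $\nabla W_\tau[Y]=2\pi\chi_\tau*\Pi(\chi_\tau*Y)$ and $\|\chi_\tau\|_{L^2}\le C/\tau$. Hence
\[
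\frac1t\osc_{K(b,t)}W_\tau[Y]\le\frac C\tau\,\big\|\Pi(\chi_\tau*Y)\big\|_{L^2(B(b,2t))}.
\]
By \eqref{osc} and the Cauchy--Schwarz inequality in $b$,
\begin{equation}\label{long}
\big|\mathcal T\big(W_\tau[Y]\big)\big|\le C_g\,\frac t\tau\,\big(\E\|\chi_\tau*Y\|^2\big)^{1/2}.
\end{equation}
Define
\[
\ep_s(\tau)=\Big(\E\big|\chi_\tau*(A_s-\bar A_s)(0)\big|^2\Big)^{1/2}.
\]
This quantity is bounded by $C$. For fixed $s$ it tends to $0$ as $\tau\to\infty$, by the mean ergodic theorem. The field $\chi_\tau*Y$ differs from $\big(\chi_\tau*(A_s-\bar A_s)\big)g_L$ by $O(\tau/L^2)$, on a set of area $O(L^2)$. By stationarity,
\begin{equation}\label{erg}
\limsup_{L\to\infty}\E\|\chi_\tau*Y\|^2\le\ep_s(\tau)^2\|g\|^2 .
\end{equation}

\medskip\noindent{\it Step 4: Conclusion.} Combining \eqref{reduction}--\eqref{erg}, we obtain for every $\tau\in[s,t]$
\[
e(s,t)\le C_g\Big(\frac st\log\frac{2t}s+\frac\tau t+\frac t\tau\,\ep_s(\tau)\Big).
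\]
The choice $\tau=t$ gives $e(s,t)\le C_g$. For fixed $s$ and $\delta\in(0,1)$, the choice $\tau=\delta t$ gives $\limsup_{t\to\infty}e(s,t)\le C_g\delta$. Since $\delta$ is arbitrary, Proposition \ref{second} follows. \qed

\begin{thebibliography}{BBNY}

\bibitem[BBNY]{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem, {\it Adv. Theor. Math. Phys.} {\bf 23} (2019), 841--1002.

\bibitem[BW]{BW} R. Bauerschmidt, C. Webb, The Coleman correspondence at the free fermion point, {\it J. Eur. Math. Soc.} {\bf 26} (2024), 3137--3241.

\bibitem[Be]{Be} V. L. Berezinskii, Destruction of long-range order in one-dimensional and two-dimensional systems having a continuous symmetry group I, {\it Sov. Phys. JETP} {\bf 32} (1971), 493--500.

\bibitem[BS1]{BS1} J. Boursier, S. Serfaty, Dipole formation in the two-component plasma, arXiv:2410.01025.

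\bibitem[BS2]{BS2} J. Boursier, S. Serfaty, Multipole and Berezinskii--Kosterlitz--Thouless transitions in the two-component plasma, arXiv:2509.09449.

\bibitem[BF]{BF} D. Brydges, P. Federbush, Debye screening, {\it Comm. Math. Phys.} {\bf 73} (1980), 197--246.

\bibitem[BM]{BM} D. Brydges, Ph. A. Martin, Coulomb systems at low density: a review, {\it J. Stat. Phys.} {\bf 96} (1999), 1163--1330.

\bibitem[CL]{CL} J.-M. Caillol, D. Levesque, Low-density phase diagram of the two-dimensional Coulomb gas, {\it Phys. Rev. B} {\bf 33} (1986), 499--509.

\bibitem[DL]{DL} L. D'Alimonte, P. Lammers, Free energy analyticity of the disordered XY model and Debye screening in the 2D Coulomb gas, arXiv:2603.28734.

\bibitem[DH]{DH} J. Dimock, T. R. Hurd, Sine-Gordon revisited, {\it Ann. Henri Poincar\'e} {\bf 1} (2000), 499--541.

\bibitem[Fa]{Fa} P. Falco, Kosterlitz--Thouless transition line for the two dimensional Coulomb gas, {\it Comm. Math. Phys.} {\bf 312} (2012), 559--609.

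\bibitem[FLL]{FLL} M. E. Fisher, X.-J. Li, Y. Levin, On the absence of intermediate phases in the two-dimensional Coulomb gas, {\it J. Stat. Phys.} {\bf 79} (1995), 1--11.

\bibitem[FP]{FP} J. Fr\"ohlich, Y. M. Park, Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems, {\it Comm. Math. Phys.} {\bf 59} (1978), 235--266.

\bibitem[FS]{FS} J. Fr\"ohlich, T. Spencer, The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas, {\it Comm. Math. Phys.} {\bf 81} (1981), 527--602.

\bibitem[GN]{GN} G. Gallavotti, F. Nicol\`o, The ``screening phase transitions'' in the two-dimensional Coulomb gas, {\it J. Stat. Phys.} {\bf 39} (1985), 133--156.

\bibitem[Gr]{Gr} J. Groeneveld, Two theorems on classical many-particle systems, {\it Phys. Lett.} {\bf 3} (1962), 50--51.

\bibitem[HT]{HT} C. Hofer-Temmel, Shearer's point process, the hard-sphere model and a continuum Lov\'asz local lemma, arXiv:1312.0850.

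\bibitem[KT]{KT} J. M. Kosterlitz, D. J. Thouless, Ordering, metastability and phase transitions in two-dimensional systems, {\it J. Phys. C} {\bf 6} (1973), 1181--1203.

\bibitem[LS]{LS} T. Lebl\'e, S. Serfaty, Fluctuations of two dimensional Coulomb gases, {\it Geom. Funct. Anal.} {\bf 28} (2018), 443--508.

\bibitem[LSZ]{LSZ} T. Lebl\'e, S. Serfaty, O. Zeitouni, Large deviations for the two-dimensional two-component plasma, {\it Comm. Math. Phys.} {\bf 350} (2017), 301--360.

\bibitem[MK]{MK} D. H. U. Marchetti, A. Klein, Power-law falloff in two-dimensional Coulomb gases at inverse temperature $\beta>8\pi$, {\it J. Stat. Phys.} {\bf 64} (1991), 135--162.

\bibitem[Ma]{Ma} Ph. A. Martin, Sum rules in charged fluids, {\it Rev. Mod. Phys.} {\bf 60} (1988), 1075--1127.

\bibitem[MG]{MG} Ph. A. Martin, Ch. Gruber, A new proof of the Stillinger--Lovett complete shielding condition, {\it J. Stat. Phys.} {\bf 31} (1983), 691--710.

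\bibitem[Me]{Me} N. D. Mermin, Absence of ordering in certain classical systems, {\it J. Math. Phys.} {\bf 8} (1967), 1061--1064.

\bibitem[NZ]{NZ} X. X. Nguyen, H. Zessin, Integral and differential characterizations of the Gibbs process, {\it Math. Nachr.} {\bf 88} (1979), 105--115.

\bibitem[ST]{ST} L. \v Samaj, I. Trav\v enec, The statistical mechanics of the classical two-dimensional Coulomb gas is exactly solved, {\it J. Stat. Phys.} {\bf 101} (2000), 713--730.

\bibitem[SS]{SS} E. Sandier, S. Serfaty, 2D Coulomb gases and the renormalized energy, {\it Ann. Probab.} {\bf 43} (2015), 2026--2083.

\bibitem[St]{St} C. Stein, A bound for the error in the normal approximation to the distribution of a sum of dependent random variables, {\it Proc. Sixth Berkeley Symp. Math. Statist. Probab.}, vol. II (1972), 583--602.

\bibitem[SL]{SL} F. H. Stillinger, R. Lovett, General restriction on the distribution of ions in electrolytes, {\it J. Chem. Phys.} {\bf 49} (1968), 1991--1994.

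\bibitem[Ya]{Ya} W.-S. Yang, Debye screening for two-dimensional Coulomb systems at high temperatures, {\it J. Stat. Phys.} {\bf 49} (1987), 1--32.

\end{thebibliography}

\end{document}
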